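\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\GU}{\textsc{GapUnion}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}

\title{A Square-Root Threshold for Entrywise $\ell_1$-Low Rank Approximation}
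\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $\ell_1$-low rank approximation, the input is an $n\times d$ matrix $A$ and an integer $k$, and the task is to find a rank-$k$ matrix $L$ with $\sum_{i,j}|A_{i,j}-L_{i,j}|$ as small as possible. Song, Woodruff and Zhong gave a polynomial time algorithm with approximation factor $\poly(k)\log d$, and showed that row subset selection and oblivious sketching stall at about $\sqrt{k}$. Whether a polynomial loss is necessary for general algorithms has remained open.

We show that it is. Unless $\NP\subseteq\BPP$, for every $\delta>0$ no polynomial time algorithm achieves factor $k^{1/2-\delta}$, even if it may output rank $k+k^{1-\delta}$. With this slack in the rank, the exponent $1/2$ cannot be improved: we give a deterministic algorithm which, for any $0\le t\le k$, outputs rank $k+t$ and achieves factor $O(k/\sqrt{t+1})$. If SAT requires randomized time $2^{n^{\Omega(1)}}$, the lower bound extends to output rank $(1+\gamma)k$ for a constant $\gamma>0$, where our algorithm achieves $O(\sqrt{k})$.

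For the entrywise $\ell_p$-norm with $1\le p<2$, the same results hold with threshold $k^{1/p-1/2}$. The NP-hardness proof is a direct reduction from Clique and does not use the PCP theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}

The singular value decomposition (SVD) finds the best rank-$k$ approximation of a matrix when the error is a sum of squares. A few corrupted entries can dominate such a sum, so one often minimizes the sum of absolute errors instead. More generally, write $\|C\|_p=(\sum_{i,j}|C_{i,j}|^p)^{1/p}$ and
\[
\OPT_k(A)=\min_{\rank(L)\le k}\|A-L\|_p .
\]
We say that an algorithm achieves \emph{factor $\rho$ with output rank $k'$} if, given $A\in\R^{n\times d}$ and $k$, it returns with probability at least $2/3$ a matrix $L$ such that
\[
\rank(L)\le k'\qquad\text{and}\qquad \|A-L\|_p\le\rho\cdot\OPT_k(A).
\]
The basic case is $p=1$ and $k'=k$.

Song, Woodruff and Zhong \cite{swz17} gave the first approximation algorithms for this problem, including a polynomial time algorithm with factor $\poly(k)\log d$. Later work analyzed column subset selection for all $p$ \cite{cgklpw17,dwzzr19}. For $1\le p<2$, Mahankali and Woodruff \cite{mw21} obtained in polynomial time both factor $\poly(k)$ with output rank $k$, and factor $\wt{O}(k^{1/p-1/2})$ with output rank $\wt{O}(k)\log d$. Factor $1+\epsilon$ is possible in time exponential in $\poly(k/\epsilon)$ \cite{bbbklw19,mw21}; see \cite{abh26} for the range $p>2$. For $p=1$, it is shown in \cite{swz17} that neither $\poly(k)$ rows of $A$ nor an oblivious sketch with $\poly(k)$ rows can guarantee factor $k^{1/2-\delta}$. That lower bound concerns two particular families of algorithms.

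Much less is known about general algorithms. Gillis and Vavasis \cite{gv18} proved that the exact problem is NP-hard for $p=1$. Under the Exponential Time Hypothesis (ETH), \cite{swz17} ruled out factor $1+1/\log^{1+\delta}(nd)$. Ban et al.\ \cite{bbbklw19} ruled out every constant factor for $1<p<2$ under the Small Set Expansion Hypothesis. The strongest lower bound we know of is due to Bhattiprolu \cite{b26}. It rules out factor $2^{\log^{1-\delta}n}$ for $p=1$ unless $\NP$ has randomized quasi-polynomial time algorithms. All of these are consistent with a polynomial time $k^{0.01}$-approximation. This paper addresses the following question.
\begin{center}
\emph{Is a polynomial loss in $k$ necessary, and if so, what is the right exponent?}
\end{center}

\subsection{Our Results}

A polynomial loss is necessary. Unless $\NP\subseteq\BPP$, no polynomial time algorithm for $\ell_1$-low rank approximation achieves factor $k^{1/2-\delta}$, for any constant $\delta>0$. The hard matrices have integer entries bounded by $\poly(k)$ and at most $k^{1+\delta}$ rows and columns. It is hard even to estimate the optimal cost, and the problem stays hard if the output may have rank $k+k^{1-\delta}$.

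{\bf A Matching Algorithm:} We give a deterministic algorithm with output rank $k+t$ and factor $O(k/\sqrt{t+1})$, for any $0\le t\le k$. It rescales the rows and columns of $A$ and truncates an SVD. With output rank $k+k^{1-\delta}$ its factor is $O(k^{1/2+\delta/2})$, so the two exponents meet at $1/2$ as $\delta\to0$.

{\bf Sharper Bounds under Stronger Assumptions:} Under the randomized ETH, the upper and lower bounds agree up to polylogarithmic factors. If SAT has no randomized $2^{n^{\epsilon}}$ time algorithm for some $\epsilon>0$, then $1/2$ is the exact exponent for output rank $(1+\gamma)k$, for every small enough constant $\gamma>0$. Table~\ref{tab:results} collects these statements.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
Output rank & Achievable & Not achievable & Assumption \\ \hline
$k$ & $O(k)$ & $k^{1/2-\delta}$ & $\NP\not\subseteq\BPP$ \\
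$k+k^{1-\delta}$ & $O(k^{1/2+\delta/2})$ & $k^{1/2-\delta}$ & $\NP\not\subseteq\BPP$ \\
$k+k/\log^Ck$ & $O(\sqrt{k}\log^{C/2}k)$ & $\sqrt{k}/\log^Ck$ & randomized ETH \\
$(1+\gamma)k$ & $O(\sqrt{k})$ & $k^{1/2-\delta}$ & SAT $\notin\mathsf{BPTIME}(2^{n^\epsilon})$ \\ \hline
\end{tabular}
\caption{Polynomial time approximation factors for $p=1$. Here $\delta>0$ is any small constant, $C$ is a large constant, and $\gamma>0$ is a small constant depending only on $\epsilon$.}\label{tab:results}
\end{table}

{\bf $\ell_p$-Low Rank Approximation:} For $1\le p<2$, every factor in the table is multiplied by $k^{1/p-1}$, so the threshold is $k^{1/p-1/2}$. The lower bounds hold for $0<p<1$ as well.

\begin{remark}
For output rank exactly $k$ we do not determine the exponent: for $p=1$ our bounds place it in $[1/2,1]$. Our lower bounds also say nothing about output rank $Ck$ for a large constant $C$, and our reduction is randomized.
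\end{remark}

\subsection{Technical Overview}

We describe the case $p=1$. Let $b$ be a size parameter. In this overview we ignore factors polynomial in the size of the input graph, since $b$ will be a much larger polynomial.

{\bf Where the Square Root Comes From:} Consider two $b\times b$ matrices whose singular values are all about $1$. The identity has $\ell_1$-norm $b$, while a random rotation has $\ell_1$-norm about $b^{3/2}$. We construct a matrix whose rank can be lowered to $k\approx b$ by adding a few multiples of the identity if a graph has a clique. If the graph has no clique, every successful correction costs as much as a rotation. The gap of $\sqrt{b}$ therefore comes from the norm, and the combinatorial problem needs no gap of its own.

{\bf From Graphs to Rank:} Given a bipartite graph, we want to choose $r$ left vertices with as few neighbors as possible. This generalizes Clique. Replace each left vertex by $B$ rows, each right vertex by $b$ columns, and each edge by a block of independent random signs, and call the result $G$. The rows belonging to a set $S$ of left vertices have rank at most $b|\Nb(S)|$, where $\Nb(S)$ is the neighborhood of $S$. We relax the choice of $S$ to the choice of a matrix $\Psi$ with $rB$ orthonormal rows, and ask whether $\Psi G$ has small rank. For unrestricted $\Psi$ the answer is trivially yes, because $G$ has a large left kernel. The point is that the adversary cannot afford to describe this kernel.

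{\bf Why Cheap Corrections Cannot Cheat:} Fix $\Psi$ before drawing $G$. After projecting away the column span of $\Psi G$, the matrix $\Psi$ still has noticeable weight on almost $r$ left vertices. Almost every column attached to a neighbor of these vertices is then far from the span of all the other columns. So if the graph has no good set $S$, the matrix $\Psi G$ is far from low rank. By Talagrand's inequality this fails with probability only about $\exp(-b^2)$. On the other hand, a matrix of $\ell_1$-norm well below $b^{3/2}$ can be rounded, with small Frobenius error, to one with far fewer than $b^2$ nonzero entries. A union bound over the rounded matrices finishes the argument.

{\bf Forcing the Shape of the Correction:} We mix the row blocks of $G$ by a small random matrix, split the result into two parts $X$ and $Y$, and set
\[
A=\begin{bmatrix}0&\lambda Y\\ \lambda I&\lambda^2X\end{bmatrix}.
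\]
For large $\lambda$, only a change $F$ to the zero block has a noticeable effect. The Schur complement is then $\lambda(Y-FX)$, which is a matrix of the form $\Psi G$ up to a change of basis.

{\bf The Algorithm:} Let $E$ be the error of an optimal solution. Suppose we divide each row and column of $A$ by the square root of the corresponding row or column sum of $|E|$. In this scaling $E$ has small spectral norm, and truncating the SVD loses only $O(\sqrt k)$. We do not know these sums. However, whenever the singular values $\sigma_{k+1},\dots,\sigma_{2k}$ are too large in the current scaling, the leverage scores of the top $2k$ singular vectors correlate with the unknown sums. We add those scores to the current weights, and a logarithmic potential shows that a good scaling soon appears.

{\bf Origin of the Ingredients:} The comparison between sparse corrections and the entropy of a random matrix is the counting argument behind Valiant's bound for rigidity \cite{v77}; see \cite{l01} for rigidity measured by norms. Blowing up a graph into large blocks also appears in \cite{gv18}, with Hadamard blocks, and very large entries are used in \cite{swz17} to pin down part of a solution. Random matrices serve as gadgets for other hardness results over the reals in \cite{bglr25,b26}. Passing from distances between columns to singular values is a tool of Tao and Vu \cite{tv10}. The reweighting in our algorithm is in the spirit of Lewis weights \cite{cp15} and Forster's transform \cite{f02}.

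\subsection{Main Theorems and a Roadmap}

\begin{theorem}[Informal Version of Theorem~\ref{thm:np}]
Let $0<p<2$ and $\delta>0$. Unless $\NP\subseteq\BPP$, no polynomial time algorithm achieves factor $k^{1/p-1/2-\delta}$ with output rank $k+k^{1-\delta}$.
\end{theorem}

\begin{theorem}[Informal Version of Theorem~\ref{thm:alg}]
Let $1\le p<2$ and $0\le t\le k$. There is a deterministic polynomial time algorithm that achieves factor $O(k^{1/p}/\sqrt{t+1})$ with output rank $k+t$.
\end{theorem}

\begin{theorem}[Informal Version of Corollary~\ref{cor:threshold}]
Let $1\le p<2$, and suppose SAT requires randomized time $2^{n^{\Omega(1)}}$. For every small enough constant $\gamma>0$, the best polynomial time factor with output rank $(1+\gamma)k$ is $k^{1/p-1/2}$, up to $k^{\delta}$ for arbitrarily small $\delta>0$.
\end{theorem}

\paragraph{Road map}
Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:prelim} states the standard tools we use. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:hardness} proves the lower bounds and can be read independently of Section~\ref{sec:alg}.

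\appendix

\section{Notation}\label{sec:notation}

Let $[n]=\{1,\dots,n\}$. Throughout, $p\in(0,2)$ is a fixed constant and
\[
\alpha=\frac1p-\frac12 .
\]
Implicit constants may depend on $p$. For a matrix $X$, we write $X^i$ for its $i$-th row, $X_j$ for its $j$-th column, and $X_T$ for the submatrix of columns in $T$. Its singular values are $\sigma_1(X)\ge\sigma_2(X)\ge\cdots$, extended by zeros. The spectral, Frobenius and nuclear norms are $\|X\|_2$, $\|X\|_F$ and $\|X\|_*$. Since $p<2$, we have $\|X\|_F\le\|X\|_p$. We also set
\[
\|X\|_{(j)}=\Big(\sum_{l\le j}\sigma_l(X)^2\Big)^{1/2},\qquad \dist_j(X)=\min_{\rank(X')\le j}\|X-X'\|_F .
\]
The diagonal matrix with diagonal $u$ is $D_u$, and $\otimes$ is the Kronecker product.

The lower bounds are in the Turing machine model. For the algorithm we follow the usual convention for this problem: we count operations on real numbers and treat the SVD as a polynomial time primitive.

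\section{Preliminaries}\label{sec:prelim}

\subsection{Singular values}

\begin{fact}[Ky Fan; Eckart--Young--Mirsky]\label{fac:ey}
The function $\|\cdot\|_{(j)}$ is a norm. It is at most $\|\cdot\|_F$, with equality on matrices of rank at most $j$. Moreover,
\[
\dist_j(X)^2=\sum_{l>j}\sigma_l(X)^2=\|X\|_F^2-\|X\|_{(j)}^2,\qquad
\min_{\rank(X')\le j}\|X-X'\|_*=\sum_{l>j}\sigma_l(X).
\]
\end{fact}

It is immediate from the definition that $\dist_j$ is $1$-Lipschitz in the Frobenius norm, that it does not increase when columns are deleted, and that $\dist_j(KX)\le\|K\|_2\dist_j(X)$.

\begin{fact}[Negative second moment identity \cite{tv10}]\label{fac:neg}
Suppose $Z$ has $m$ linearly independent columns, and let $d_c$ be the Euclidean distance from column $c$ to the span of the others. Then $\sum_{l=1}^m\sigma_l(Z)^{-2}=\sum_{c=1}^md_c^{-2}$.
\end{fact}

\subsection{Random signs}

Both facts below can be found in \cite{v18}. The constants $c_0,C_0>0$ are absolute.

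\begin{fact}[Talagrand's inequality \cite{t95}]\label{fac:tal}
Let $f:\R^m\to\R$ be convex and $1$-Lipschitz, and let $\xi$ be uniform in $\{-1,1\}^m$. For all $x\ge0$, $\Pr[\,|f(\xi)-\E f(\xi)|\ge x\,]\le2\exp(-c_0x^2)$.
\end{fact}

\begin{fact}\label{fac:op}
Let $G$ be an $m_1\times m_2$ matrix with independent mean-zero entries in $[-1,1]$. With probability at least $0.99$, $\|G\|_2\le C_0(\sqrt{m_1}+\sqrt{m_2})$.
\end{fact}

\subsection{Random integer matrices}

\begin{lemma}\label{lem:omega}
Let $1\le m\le N$, and let $\Omega$ be an $m\times m$ matrix with independent entries uniform in $[100N]$. With probability at least $0.99$, $\Omega$ is invertible and $\|\Omega^{-1}\|_F\le2N$.
\end{lemma}

\begin{proof}
Fix all rows except row $i$, and choose a unit vector $\nu$ orthogonal to them. Some coordinate has $|\nu_j|\ge1/\sqrt m$. Now fix all of row $i$ except its $j$-th entry. At most one integer value of this entry gives $|\langle\Omega^i,\nu\rangle|<1/(2\sqrt m)$. By a union bound over $i$, with probability at least $1-m/(100N)$ every row is at distance at least $1/(2\sqrt m)$ from the span of the others. Then $\Omega$ is invertible, and Fact~\ref{fac:neg} applied to $\Omega^\top$ gives $\|\Omega^{-1}\|_F^2\le4m^2$.
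\end{proof}

\section{$\ell_p$-Low Rank Approximation by Reweighted SVD}\label{sec:alg}

In this section $1\le p<2$, so $0<2\alpha\le1$. Section~\ref{sec:rescale} relates the $\ell_p$-norm to the singular values of rescaled matrices. Section~\ref{sec:algmain} states and analyzes the algorithm.

\subsection{Rescaling rows and columns}\label{sec:rescale}

\begin{definition}
A \emph{weight vector} is a probability vector $w=(u,v)\in\R^n\times\R^d$ with positive entries. For $X\in\R^{n\times d}$, let $R_w(X)=D_u^{-\alpha}XD_v^{-\alpha}$.

For a nonzero $E\in\R^{n\times d}$, and for $U\in\R^{n\times m}$ and $V\in\R^{d\times m}$ with orthonormal columns, define two probability vectors in $\R^{n+d}$:
\begin{align*}
\pi(E)&=\frac{1}{2\|E\|_p^p}\big(\|E^1\|_p^p,\dots,\|E^n\|_p^p,\ \|E_1\|_p^p,\dots,\|E_d\|_p^p\big),\\
\lev(U,V)&=\frac1{2m}\big(\|U^1\|_2^2,\dots,\|U^n\|_2^2,\ \|V^1\|_2^2,\dots,\|V^d\|_2^2\big).
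\end{align*}
\end{definition}

\begin{claim}\label{cla:weights}
For all weight vectors $w,w'$ and every $X\in\R^{n\times d}$:

{\rm (I)} $\|X\|_p\le\|R_w(X)\|_F$.

{\rm (II)} If $w'\ge w/2$ entrywise, then $\sigma_l(R_{w'}(X))\le2\sigma_l(R_w(X))$ for all $l$.
\end{claim}

\begin{proof}
Since $\alpha p=1-p/2$, H\"older's inequality gives
\[
\|X\|_p^p=\sum_{i,j}|R_w(X)_{i,j}|^p(u_iv_j)^{1-p/2}\le\|R_w(X)\|_F^p\Big(\sum_{i,j}u_iv_j\Big)^{1-p/2}\le\|R_w(X)\|_F^p .
\]
For (II), $R_{w'}(X)$ is obtained from $R_w(X)$ by multiplying on each side by a diagonal matrix of norm at most $2^\alpha\le\sqrt2$.
\end{proof}

\begin{lemma}\label{lem:nuclear}
Let $w$ be a weight vector, let $E\ne0$, and let $U,V$ each have $m$ orthonormal columns. Put $\pi=\pi(E)$ and $\tau=\lev(U,V)$. Then
\[
\|U^\top R_w(E)V\|_*\le2m^{1/p}\Big(\sum_{a=1}^{n+d}\frac{\pi_a\tau_a}{w_a}\Big)^{2\alpha}\|E\|_p .
\]
\end{lemma}

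\begin{proof}
For some orthogonal $m\times m$ matrix $O$, the left side equals $\langle R_w(E),Z\rangle$ with $Z=UOV^\top$. We have $\|Z\|_F^2=m$ and $|Z_{i,j}|\le\|U^i\|_2\|V^j\|_2=2m\sqrt{\tau_i\tau_{n+j}}$. Hence
\[
\frac{|Z_{i,j}|}{\sqrt{u_iv_j}}\le x_{i,j}:=m\Big(\frac{\tau_i}{u_i}+\frac{\tau_{n+j}}{v_j}\Big).
\]
Under the distribution $|E_{i,j}|^p/\|E\|_p^p$, the mean of $x_{i,j}$ is $\bar x=2m\sum_a\pi_a\tau_a/w_a$. Note that $1-2\alpha=2(1-1/p)$ and $2\alpha p=2-p\le1$. Therefore
\begin{align*}
\langle R_w(E),Z\rangle
&\le\sum_{i,j}|Z_{i,j}|^{1-2\alpha}\cdot|E_{i,j}|\,x_{i,j}^{2\alpha}\\
&\le m^{1-1/p}\Big(\sum_{i,j}|E_{i,j}|^px_{i,j}^{2-p}\Big)^{1/p}&&\text{by H\"older's inequality}\\
&\le m^{1-1/p}\,\|E\|_p\,\bar x^{2\alpha}&&\text{by Jensen's inequality.}
\end{align*}
For $p=1$ the factor $|Z_{i,j}|^{1-2\alpha}$ is absent and the second step is an equality. The lemma follows from $1-1/p+2\alpha=1/p$ and $2^{2\alpha}\le2$.
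\end{proof}

\subsection{$O(k^{1/p}/\sqrt{t+1})$-approximation with output rank $k+t$}\label{sec:algmain}

Appending zero rows and columns does not change $\OPT_k(A)$, and deleting them from the output does not increase its rank or cost. So we assume $n,d\ge2k$.

\begin{algorithm}[h]\caption{Reweighted SVD}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{ReweightedSVD}{$A,n,d,k,t$} \Comment{Theorem~\ref{thm:alg}}
\State $W^{(0)}\leftarrow(1,\dots,1)\in\R^{n+d}$.
\For{$s=0\to(n+d)^2-1$}
\State $w^{(s)}\leftarrow W^{(s)}/(n+d+s)$, and compute an SVD of $R_{w^{(s)}}(A)$.
\State Define $L^{(s)}$ so that $R_{w^{(s)}}(L^{(s)})$ is this SVD truncated to rank $k+t$.
\State Let $U,V$ hold the top $2k$ left and right singular vectors.
\State $\tau^{(s)}\leftarrow\lev(U,V)$ and $W^{(s+1)}\leftarrow W^{(s)}+\tau^{(s)}$.
\EndFor
\State \Return the $L^{(s)}$ with the smallest $\|A-L^{(s)}\|_p$.
\EndProcedure
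\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:alg}
Let $1\le p<2$, $k\ge1$ and $0\le t\le k$. Algorithm~\ref{alg:main} computes $(n+d)^2$ singular value decompositions and returns a matrix $L$ of rank at most $k+t$ with
\[
\|A-L\|_p\le O\Big(\frac{k^{1/p}}{\sqrt{t+1}}\Big)\cdot\OPT_k(A).
\]
\end{theorem}

\begin{proof}
Write $\OPT=\OPT_k(A)$. If $\OPT=0$, then every $L^{(s)}$ equals $A$. Otherwise let $L^*$ be an optimal solution, and put $E=A-L^*$ and $\pi=\pi(E)$. The entries of $W^{(s)}$ sum to $n+d+s$, so $w^{(s)}$ is a weight vector.

\begin{claim}\label{cla:goodround}
In some round, $\rho_s:=\sum_a\pi_a\tau^{(s)}_a/w^{(s)}_a$ is at most $4$.
\end{claim}

\begin{proof}
Let $D=n+d$ and $\Phi_s=\sum_a\pi_a\ln W^{(s)}_a$. Then $\Phi_0=0$ and $\Phi_{D^2}\le\ln(1+D^2)$. We have $\tau^{(s)}_a/W^{(s)}_a\le1$, and $\ln(1+x)\ge x/2$ on $[0,1]$. So $\Phi_{s+1}-\Phi_s\ge\rho_s/(2(D+s))$. If every $\rho_s$ exceeded $4$, we would get
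\[
\Phi_{D^2}>\sum_{s=0}^{D^2-1}\frac{2}{D+s}\ge2\ln(1+D)>\ln(1+D^2),
\]
a contradiction.
\end{proof}

Fix such a round, and write $w=w^{(s)}$, $L=L^{(s)}$ and $\sigma_l=\sigma_l(R_w(A))$. The matrix $U^\top R_w(A)V$ is diagonal with entries $\sigma_1,\dots,\sigma_{2k}$. It differs from $U^\top R_w(L^*)V$, which has rank at most $k$, by $U^\top R_w(E)V$. By Fact~\ref{fac:ey} and Lemma~\ref{lem:nuclear},
\[
\sigma_{k+1}+\dots+\sigma_{2k}\le\|U^\top R_w(E)V\|_*\le\Lambda:=16k^{1/p}\OPT .
\]
Thus $\sigma_{k+j}\le\Lambda/\min(j,k)$ for every $j\ge1$. Using $t+1\le2k$,
\begin{equation}\label{eq:tail}
\|R_w(A-L)\|_{(3k)}^2=\sum_{j=t+1}^{t+3k}\sigma_{k+j}^2\le\Lambda^2\Big(\frac2{t+1}+\frac3k\Big)\le\frac{8\Lambda^2}{t+1}.
\end{equation}

For the analysis only, consider the weight vector $w'=(w+\pi)/2$. Apply Lemma~\ref{lem:nuclear} to $w'$ and the top $j$ singular vectors of $R_{w'}(E)$. Since $\pi_a/w'_a\le2$, we get $j\,\sigma_j(R_{w'}(E))\le4j^{1/p}\OPT$. Hence
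\begin{equation}\label{eq:err}
\|R_{w'}(E)\|_{(3k)}^2\le16\OPT^2\sum_{j=1}^{3k}j^{2\alpha-1}\le\frac{8(3k)^{2\alpha}}{\alpha}\OPT^2 .
\end{equation}
The matrix $L-L^*=E-(A-L)$ has rank at most $3k$. Therefore
\begin{align*}
\|L-L^*\|_p&\le\|R_{w'}(L-L^*)\|_{(3k)}&&\text{by Claim~\ref{cla:weights}(I) and Fact~\ref{fac:ey}}\\
&\le\|R_{w'}(E)\|_{(3k)}+2\|R_w(A-L)\|_{(3k)}&&\text{by Claim~\ref{cla:weights}(II)}\\
&\le O\big(k^\alpha+k^{1/p}/\sqrt{t+1}\big)\OPT&&\text{by \eqref{eq:tail} and \eqref{eq:err}.}
\end{align*}
Finally, $\|A-L\|_p\le\OPT+\|L-L^*\|_p$ and $1\le k^\alpha\le\sqrt2\,k^{1/p}/\sqrt{t+1}$.
\end{proof}

\section{Hardness}\label{sec:hardness}

In this section $0<p<2$. Section~\ref{sec:gap} defines the graph problem we start from, and Section~\ref{sec:reduction} gives the reduction. Sections~\ref{sec:complete}--\ref{sec:sound} analyze it. Section~\ref{sec:np} derives NP-hardness, and Section~\ref{sec:stronger} treats the stronger assumptions.

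\subsection{A gap problem on bipartite graphs}\label{sec:gap}

The following is a gap version of the Minimum Union problem \cite{cdkkr16}.

\begin{definition}[\GU]
An instance consists of a bipartite graph with left vertices $[N]$ and right vertices $[M]$, integers $1\le r<N$, $0\le y\le M$ and $g\ge1$, and a rational number $h\in[1/2,N]$. For $S\subseteq[N]$, let $\Nb(S)\subseteq[M]$ be the set of neighbors of $S$. The task is to distinguish two cases.
\begin{itemize}
\item YES: some $S$ with $|S|=r$ has $|\Nb(S)|\le y$.
\item NO: every $S$ with $|S|\ge r-h$ has $|\Nb(S)|\ge y+g$.
\end{itemize}
\end{definition}

We write $i\sim e$ when left vertex $i$ is adjacent to right vertex $e$, and we put $Q=N+M$. We assume throughout that $Q$ exceeds a sufficiently large constant depending on $p$.

\subsection{The reduction}\label{sec:reduction}

Let $b$ be an even integer with $Q^5\le b\le2^Q$. Set
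\[
B=\lceil2Mb/h\rceil,\qquad\lambda=b^{\lceil8/p\rceil+1},\qquad k=(N-r)B+yb .
\]
Since $1/2\le h\le N$, we have $b/Q\le B\le4Mb$. It follows that
\begin{equation}\label{eq:sizes}
NB\le Q^2b,\qquad N^2B\le Q^3b,\qquad NB\cdot Mb\le Q^3b^2,\qquad b/Q\le k\le Q^3b .
\end{equation}

Draw two independent random matrices.
\begin{itemize}
\item $G\in\{-1,0,1\}^{NB\times Mb}$ is divided into $N\times M$ blocks of size $B\times b$. Block $(i,e)$ has independent uniform signs if $i\sim e$, and is zero otherwise.
\item $\Omega\in\R^{N\times N}$ has independent entries uniform in $[100N]$. Thus $\|\Omega\|_F\le100N^2$. Let $\Omega'$ be its first $N-r$ rows and $\Omega''$ its last $r$ rows.
\end{itemize}
Define $X=(\Omega'\otimes I_B)G$, $Y=(\Omega''\otimes I_B)G$, and
\begin{equation}\label{eq:A}
A=\begin{bmatrix}0&\lambda Y\\ \lambda I_{(N-r)B}&\lambda^2X\end{bmatrix}.
\end{equation}
This is an integer matrix with at most $Q^3b$ rows and columns. Its entries are bounded by $\poly(b)$, and it can be built in time $\poly(b)$.

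\begin{theorem}\label{thm:reduction}
Each of the following holds with probability at least $0.97$ over $G$ and $\Omega$.

{\rm (I)} For a YES instance, $\OPT_k(A)\le Q^{4+3/p}\,b^{1/p}$.

{\rm (II)} For a NO instance, $\OPT_{k+gb/2}(A)>\Theta:=b^{2/p-1/2}/Q^{4+10/p}$.
\end{theorem}

\subsection{Completeness}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(I)]
Fix a set $S$ with $|S|=r$ and $|\Nb(S)|\le y$, and let $T=[N]\setminus S$. By Lemma~\ref{lem:omega}, with probability at least $0.99$ the square matrix $\Omega'_T$ has an inverse of Frobenius norm at most $2N$. Let
\[
F_0=\Omega''_T(\Omega'_T)^{-1},\qquad F=F_0\otimes I_B,
\]
and let $L$ be $A$ with its zero block replaced by $F$. Taking the Schur complement of $\lambda I$,
\[
\rank(L)=(N-r)B+\rank(Y-FX),\qquad Y-FX=\big((\Omega''-F_0\Omega')\otimes I_B\big)G .
\]
The columns of $\Omega''-F_0\Omega'$ indexed by $T$ vanish. So every row of $Y-FX$ is a combination of rows of $G$ that belong to vertices in $S$. These rows are supported on the at most $yb$ columns that belong to $\Nb(S)$. Hence $\rank(L)\le k$.

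The entries of $F_0$ have absolute value at most $200N^3\le Q^4$, and $F$ has at most $N^2B\le Q^3b$ nonzero entries. Thus $\|A-L\|_p=\|F\|_p\le Q^4(Q^3b)^{1/p}$.
\end{proof}

\subsection{A fixed subspace}\label{sec:fixed}

In this subsection and the next, the instance is a NO instance and
\[
\kappa=yb+gb/2 .
\]
Fix a matrix $\Psi\in\R^{rB\times NB}$ with orthonormal rows. We first show that $\Psi G$ is far from rank $\kappa$ with constant probability, and then amplify this probability.

\begin{lemma}\label{lem:constant}
With probability at least $1/2$ over $G$, $\dist_\kappa(\Psi G)^2\ge b^2/(32N)$.
\end{lemma}

\begin{proof}
Let $Z=\Psi G$ and $\theta=Mb/N$. Write $\Psi=[\Psi^{(1)},\dots,\Psi^{(N)}]$, where each block has $B$ columns. For a column $c\in[Mb]$, let $e(c)$ be the right vertex it belongs to. Let $P_c$ be the orthogonal projection of $\R^{rB}$ onto the orthogonal complement of the span of all columns of $Z$ other than $c$. Put
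\[
d_c=\|P_cZ_c\|_2,\qquad\mu_c=\sum_{i\sim e(c)}\|P_c\Psi^{(i)}\|_F^2 .
\]
Call $c$ \emph{bad} if $\mu_c\ge\theta$ and $d_c^2<\theta/2$.

\begin{claim}\label{cla:bad}
With probability at least $1/2$, at most $16N$ columns are bad.
\end{claim}

\begin{proof}
Condition on all columns of $G$ other than $c$. This determines $P_c$ and $\mu_c$. Let $\xi$ be the vector of random signs in column $c$. Then $d_c^2=\xi^\top H\xi$, where $H$ is the Gram matrix of the columns of the blocks $P_c\Psi^{(i)}$ with $i\sim e(c)$. We have $0\preceq H\preceq I$, and the trace of $H$ is $\mu_c$. So $d_c^2$ has mean $\mu_c$ and variance at most $2\|H\|_F^2\le2\mu_c$.

If $\mu_c\ge\theta$, Chebyshev's inequality gives $\Pr[d_c^2<\mu_c/2]\le8/\mu_c\le8/\theta$. The expected number of bad columns is therefore at most $8Mb/\theta=8N$. Markov's inequality gives the claim.
\end{proof}

\begin{claim}\label{cla:many}
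For every outcome of $G$, at least $(y+g)b$ columns have $\mu_c\ge\theta$.
\end{claim}

\begin{proof}
Let $P$ be the orthogonal projection onto the orthogonal complement of the span of \emph{all} columns of $Z$, and let
\[
S=\{i\in[N]:\|P\Psi^{(i)}\|_F^2\ge\theta\}.
\]
Since $\Psi\Psi^\top=I$, we have $\|P\Psi\|_F^2=\rank(P)\ge rB-Mb$. Each block has $B$ columns and spectral norm at most $1$, so $\|P\Psi^{(i)}\|_F^2\le B$. Hence
\[
rB-Mb\le|S|B+N\theta=|S|B+Mb,
\]
which gives $|S|\ge r-2Mb/B\ge r-h$. As this is a NO instance, $|\Nb(S)|\ge y+g$.

The range of $P$ is contained in the range of every $P_c$, so $\|P_c\Psi^{(i)}\|_F\ge\|P\Psi^{(i)}\|_F$. Thus $\mu_c\ge\theta$ whenever $e(c)\in\Nb(S)$.
\end{proof}

Assume the event of Claim~\ref{cla:bad}, and let $T$ be the set of columns with $d_c^2\ge\theta/2$. By the two claims and $b\ge64N$,
\[
|T|-\kappa\ge gb/2-16N\ge b/4 .
\]
Each column of $Z_T$ has squared distance at least $\theta/2$ from the span of the other columns of $Z_T$. These columns are therefore independent, and Fact~\ref{fac:neg} gives
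\[
\sum_{l=1}^{|T|}\sigma_l(Z_T)^{-2}\le\frac{2|T|}{\theta}\le2N .
\]
By the Cauchy--Schwarz inequality,
\[
\dist_\kappa(Z)^2\ge\dist_\kappa(Z_T)^2=\sum_{l=\kappa+1}^{|T|}\sigma_l(Z_T)^2\ge\frac{(|T|-\kappa)^2}{2N}\ge\frac{b^2}{32N}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:exp}
$\Pr_G[\,\dist_\kappa(\Psi G)<b/Q^3\,]\le\exp(-b^2/Q^7)$.
\end{lemma}

\begin{proof}
Let $f_1=\|\Psi G\|_F$ and $f_2=\|\Psi G\|_{(\kappa)}$. Both are convex $1$-Lipschitz functions of the random signs in $G$. By \eqref{eq:sizes}, $0\le f_2\le f_1\le\|G\|_F\le Q^{3/2}b$. By Fact~\ref{fac:ey}, $\dist_\kappa(\Psi G)^2=(f_1-f_2)(f_1+f_2)$. Hence
\[
\frac{\dist_\kappa(\Psi G)^2}{2Q^{3/2}b}\le f_1-f_2\le\dist_\kappa(\Psi G).
\]
Lemma~\ref{lem:constant} now gives
\[
\E[f_1-f_2]\ge\frac{b}{128NQ^{3/2}}\ge\frac{3b}{Q^3}.
\]
By Fact~\ref{fac:tal}, both $f_1$ and $f_2$ are within $b/Q^3$ of their means, except with probability at most $4\exp(-c_0b^2/Q^6)\le\exp(-b^2/Q^7)$. In that case $\dist_\kappa(\Psi G)\ge f_1-f_2\ge b/Q^3$.
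\end{proof}

\subsection{Soundness}\label{sec:sound}

We now take a union bound over all cheap corrections. Set
\[
s=b^2/Q^{10},\qquad\eta=\frac1{Q^4\sqrt b},\qquad\text{so that}\qquad\Theta=\eta s^{1/p}.
\]
Let $\mathcal F$ be the set of $rB\times(N-r)B$ matrices $\wt F$ whose entries are integer multiples of $\eta$ and which satisfy $\|\wt F\|_p\le\Theta$.

\begin{claim}\label{cla:net}
{\rm (I)} $|\mathcal F|\le\exp(b^2/(2Q^7))$.

{\rm (II)} If $F\in\R^{rB\times(N-r)B}$ and $\|F\|_p\le\Theta$, then some $\wt F\in\mathcal F$ has $\|F-\wt F\|_F\le\sqrt b/Q^9$.
\end{claim}

\begin{proof}
For $\wt F\in\mathcal F$, the integer matrix $\wt F/\eta$ has at most $s$ nonzero entries, each of absolute value at most $s^{1/p}$. It is thus determined by $\lfloor s\rfloor$ pairs of a position and a value, where the value may be zero. Using $NB\le Q^2b$, $3Q^4\le b$ and $\ln b\le Q$,
\[
|\mathcal F|\le\big((NB)^2\cdot3s^{1/p}\big)^s\le b^{(3+2/p)s}\le\exp\big((3+2/p)\,b^2/Q^9\big)\le\exp\big(b^2/(2Q^7)\big).
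\]
For (II), round each entry of $F$ toward zero to a multiple of $\eta$. The result lies in $\mathcal F$, and entry $(i,j)$ moves by at most $\min(\eta,|F_{i,j}|)$. So
\[
\|F-\wt F\|_F^2\le\eta^{2-p}\|F\|_p^p\le\eta^2s=b/Q^{18}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:allF}
With probability at least $0.97$, we have $\|X\|_2\le Q^4\sqrt b$, and
\[
\dist_\kappa(Y-FX)>1\qquad\text{for every $F$ with }\|F\|_p\le\Theta .
\]
\end{lemma}

\begin{proof}
By Fact~\ref{fac:op} and \eqref{eq:sizes}, with probability at least $0.99$,
\[
\|X\|_2\le\|\Omega\|_F\|G\|_2\le100N^2\cdot2C_0Q\sqrt b\le Q^4\sqrt b .
\]
By Lemma~\ref{lem:omega}, with probability at least $0.99$, $\Omega$ is invertible and $\|\Omega^{-1}\|_2\le2N$. Condition on such an $\Omega$. For $\wt F\in\mathcal F$, define
\[
K=[\,-\wt F,\ I_{rB}\,](\Omega\otimes I_B),\qquad\Psi=(KK^\top)^{-1/2}K .
\]
Then $KG=Y-\wt FX$. Every row vector $z$ satisfies
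\[
\|zK\|_2\ge\frac{\|z[-\wt F,I]\|_2}{2N}\ge\frac{\|z\|_2}{2N}.
\]
So $\Psi$ is well defined, it has orthonormal rows, and $\|(KK^\top)^{-1/2}\|_2\le2N$. It depends only on $\wt F$ and $\Omega$, and not on $G$.

By Lemma~\ref{lem:exp} and Claim~\ref{cla:net}(I), except with probability $\exp(-b^2/(2Q^7))\le0.01$, every $\wt F\in\mathcal F$ satisfies
\[
\dist_\kappa(Y-\wt FX)\ge\frac{\dist_\kappa(\Psi G)}{2N}\ge\frac b{2Q^4}.
\]
Assume all three events. Given $F$ with $\|F\|_p\le\Theta$, take $\wt F$ from Claim~\ref{cla:net}(II). Since $b\ge Q^5$,
\[
\dist_\kappa(Y-FX)\ge\frac b{2Q^4}-\|F-\wt F\|_F\|X\|_2\ge\frac b{2Q^4}-\frac b{Q^5}>1 .\qedhere
\]
\end{proof}

It remains to check that changing the other three blocks of $A$ does not help.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(II)]
Assume the event of Lemma~\ref{lem:allF}. Suppose for contradiction that $\|A-L\|_p\le\Theta$ and
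\[
\rank(L)\le k+gb/2=(N-r)B+\kappa .
\]
Write
\[
L=\begin{bmatrix}F&\lambda Y+\Delta_1\\ \lambda I+\Delta_2&\lambda^2X+\Delta_3\end{bmatrix}.
\]
Then $\|F\|_p\le\Theta$. Put $D=b^{2/p}$. Each of $F,\Delta_1,\Delta_2,\Delta_3$ has Frobenius norm at most $\Theta\le D$. Also $\|X\|_2\le b^2\le D^2$ and $\lambda\ge5D^4$.

In particular, $J=I+\Delta_2/\lambda$ is invertible with $\|J^{-1}\|_2\le2$. The Schur complement of the lower left block of $L$, divided by $\lambda$, is
\[
Z=Y+\Delta_1/\lambda-FJ^{-1}(X+\Delta_3/\lambda^2).
\]
It has rank $\rank(L)-(N-r)B\le\kappa$. Since $J^{-1}X=X-J^{-1}\Delta_2X/\lambda$,
\begin{align*}
\|Z-(Y-FX)\|_F&=\big\|\Delta_1/\lambda-FJ^{-1}(\Delta_3/\lambda^2-\Delta_2X/\lambda)\big\|_F\\
&\le\frac D\lambda+2D\Big(\frac D{\lambda^2}+\frac{D^3}\lambda\Big)\le\frac{5D^4}\lambda\le1 .
\end{align*}
So $\dist_\kappa(Y-FX)\le1$, contradicting Lemma~\ref{lem:allF}.
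\end{proof}

\begin{corollary}\label{cor:decide}
Let $c=8+16/p$. Suppose a polynomial time algorithm achieves factor $k^\alpha/Q^c$ with output rank $k+gb/2$ on the matrices \eqref{eq:A} built from a family of \GU{} instances. Then this family can be decided in randomized time $\poly(b)$.
\end{corollary}

\begin{proof}
Run the algorithm on $(A,k)$ to get $L$, and reject if $\rank(L)>k+gb/2$. On a YES instance, with probability at least $0.97\cdot2/3$ we do not reject, and
\[
\|A-L\|_p\le\frac{(Q^3b)^\alpha}{Q^c}\cdot Q^{4+3/p}\,b^{1/p}=\frac{\Theta}{Q^{3/2}}\le\frac\Theta2 .
\]
On a NO instance, with probability at least $0.97$ every $L$ that passes the rank test has $\|A-L\|_p>\Theta$. So a rough estimate of $\|A-L\|_p$ separates the two cases, and repetition reduces the error.
\end{proof}

\subsection{NP-hardness}\label{sec:np}

\begin{theorem}\label{thm:np}
Let $0<p<2$ and $0<\delta<1/p-1/2$. Unless $\NP\subseteq\BPP$, no randomized polynomial time algorithm achieves factor $k^{1/p-1/2-\delta}$ with output rank $k+k^{1-\delta}$. This holds for integer matrices with entries bounded by $\poly(k)$ and at most $k^{1+\delta}$ rows and columns.
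\end{theorem}

\begin{proof}
We reduce from Clique. We are given a graph and an integer $y\ge3$, and must decide whether there is a clique on $y$ vertices. Let $r=\binom y2$. After adding isolated edges, we may assume that the graph has $N>r$ edges and $M\ge y$ vertices, and that $Q=N+M$ is large.

Form the bipartite incidence graph, with the edges on the left and the vertices on the right. Set $g=1$ and $h=1/2$. A set of $r$ edges touches at most $y$ vertices if and only if it is the edge set of a $y$-clique. So we obtain a YES instance of \GU{} if there is such a clique, and a NO instance otherwise.

Take $b=2Q^a$, where $a\ge5$ is a constant integer with $c/(a-1)\le\delta$. By \eqref{eq:sizes}, $k\ge Q^{a-1}$, so $Q^4\le Q^c\le k^\delta$. Hence
\[
k^{\alpha-\delta}\le\frac{k^\alpha}{Q^c},\qquad k^{1-\delta}\le\frac k{Q^4}\le\frac b2,\qquad Q^3b\le Q^4k\le k^{1+\delta}.
\]
By Corollary~\ref{cor:decide}, an algorithm as in the statement would decide Clique in randomized time $\poly(Q)$.
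\end{proof}

\subsection{Using stronger assumptions}\label{sec:stronger}

The randomized ETH (cf.\ \cite{ip01}) states that for some $\epsilon>0$, 3-SAT on $\nu$ variables has no randomized algorithm running in time $2^{\epsilon\nu}$. It allows us to choose $b$ much larger.

\begin{theorem}\label{thm:eth}
Let $0<p<2$. There is a constant $C$ such that, under the randomized ETH, no randomized polynomial time algorithm achieves factor $k^{1/p-1/2}/\log^Ck$ with output rank $k+k/\log^Ck$ for all large $k$.
\end{theorem}

\begin{proof}
A 3-CNF formula on $\nu$ variables has $O(\nu^3)$ distinct clauses. The standard reduction to Clique, followed by the construction in the proof of Theorem~\ref{thm:np}, gives a \GU{} instance with $g=1$ and $Q=O(\nu^6)$.

Take $b=2^{\lceil Q^{1/7}\rceil}$. Since $k\ge b/Q\ge b^{4/5}$, we have $Q\le(\frac54\log_2k)^7\le\log^8k$. With $C=8c$ we get $\log^Ck\ge Q^c\ge Q^4$, and hence $k/\log^Ck\le b/2$. Corollary~\ref{cor:decide} would then decide the formula in randomized time $\poly(b)=2^{O(\nu^{6/7})}$.
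\end{proof}

To allow output rank $(1+\gamma)k$, we need instances in which $h/N$ and $g/M$ are constants. These come from Khot's quasi-random PCP.

\begin{theorem}[Khot \cite{k06}; see also \cite{ams11}]\label{thm:khot}
For every sufficiently small $\epsilon>0$, there are an integer $q\ge2$ and a randomized reduction with the following properties. It maps a SAT instance of size $\nu$, in time $2^{O(\nu^\epsilon)}$, to a list of $N$ subsets of $[M]$, each of size at most $q$. With high probability:
\begin{itemize}
\item If the instance is satisfiable, some subset of $[M]$ of size $M/2$ contains at least $\frac74\,2^{-q}N$ sets from the list.
\item If it is unsatisfiable, every subset of $[M]$ of size $M/2$ contains at most $\frac54\,2^{-q}N$ sets from the list.
\end{itemize}
\end{theorem}

Here $[M]$ is the set of proof locations, and the list consists of the verifier's query sets. We have weakened Khot's two fractions, which are $(1-O(1/q))2^{1-q}$ and $2^{-q}+2^{-20q}$, with $q$ large when $\epsilon$ is small.

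\begin{theorem}\label{thm:slack}
Suppose that for some $\epsilon_0>0$, SAT instances of size $\nu$ cannot be decided in randomized time $2^{\nu^{\epsilon_0}}$. Then there is a constant $\gamma_0>0$ such that, for all $0<p<2$ and $0<\delta<1/p-1/2$, no randomized polynomial time algorithm achieves factor $k^{1/p-1/2-\delta}$ with output rank $(1+\gamma_0)k$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:khot} with a small $\epsilon<\epsilon_0$. We may assume that $N$ is large, by repeating the list. We may also assume $M\ge20q$, since otherwise we can try all subsets of $[M]$. Form the incidence graph with the sets on the left, and put
\[
r=\big\lceil\tfrac74\,2^{-q}N\big\rceil,\qquad h=2^{-q-2}N,\qquad y=M/2,\qquad g=\lfloor M/(20q)\rfloor .
\]
A satisfiable formula gives a YES instance.

Suppose the formula is unsatisfiable, and let $T\subseteq[M]$ be a set of size $y+g$ that contains $x$ sets from the list. Delete $g$ uniformly random elements of $T$. Each of the $x$ sets loses an element with probability at most $qg/|T|\le1/10$. Hence $\frac9{10}x\le\frac54\,2^{-q}N$, and so
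\[
x<\tfrac32\,2^{-q}N\le r-h .
\]
Thus any $r-h$ or more left vertices have more than $y+g$ neighbors, and we have a NO instance.

Take $b=2Q^a$ as in the proof of Theorem~\ref{thm:np}, so that $k^{\alpha-\delta}\le k^\alpha/Q^c$. Now
\[
k\le NB+Mb\le2^{q+3}Mb+N+Mb\le2^{q+4}Mb,\qquad\frac{gb}2\ge\frac{Mb}{80q}.
\]
So $gb/2\ge\gamma_0k$ for $\gamma_0=2^{-q-4}/(80q)$, which depends only on $\epsilon$. By Corollary~\ref{cor:decide}, an algorithm as in the statement would decide SAT in randomized time $\poly(Q)=2^{O(\nu^\epsilon)}$, a contradiction.
\end{proof}

Combining Theorem~\ref{thm:slack} with Theorem~\ref{thm:alg} for $t=\lfloor\gamma k\rfloor$ gives the threshold.

\begin{corollary}\label{cor:threshold}
Under the assumption of Theorem~\ref{thm:slack}, let $1\le p<2$ and $0<\gamma\le\gamma_0$. With output rank $(1+\gamma)k$, factor $O(k^{1/p-1/2}/\sqrt\gamma)$ is achievable in deterministic polynomial time. For no constant $\delta>0$ is factor $k^{1/p-1/2-\delta}$ achievable in randomized polynomial time.
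\end{corollary}

\begin{thebibliography}{CDK$^+$16}

\bibitem[ABH26]{abh26}
P.~Anderson, A.~Bakshi, and S.~B. Hopkins.
Entrywise low-rank approximation and matrix $p\to q$ norms via global correlation rounding.
arXiv:2604.22699, 2026.

\bibitem[AMS11]{ams11}
C.~Amb\"uhl, M.~Mastrolilli, and O.~Svensson.
Inapproximability results for maximum edge biclique, minimum linear arrangement, and sparsest cut.
\emph{SIAM Journal on Computing}, 40(2), 2011.

\bibitem[BBB$^+$19]{bbbklw19}
F.~Ban, V.~Bhattiprolu, K.~Bringmann, P.~Kolev, E.~Lee, and D.~P. Woodruff.
A PTAS for $\ell_p$-low rank approximation.
In \emph{SODA}, 2019.

\bibitem[BGLR25]{bglr25}
V.~Bhattiprolu, V.~Guruswami, E.~Lee, and X.~Ren.
Inapproximability of finding sparse vectors in codes, subspaces, and lattices.
In \emph{FOCS}, 2025.

\bibitem[Bha26]{b26}
V.~Bhattiprolu.
Inapproximability of $\ell_1\to\ell_2$ subspace distortion.
arXiv:2611.22531, 2026.

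\bibitem[CDK$^+$16]{cdkkr16}
E.~Chlamt\'a\v{c}, M.~Dinitz, C.~Konrad, G.~Kortsarz, and G.~Rabanca.
The densest $k$-subhypergraph problem.
In \emph{APPROX}, 2016.

\bibitem[CGK$^+$17]{cgklpw17}
F.~Chierichetti, S.~Gollapudi, R.~Kumar, S.~Lattanzi, R.~Panigrahy, and D.~P. Woodruff.
Algorithms for $\ell_p$ low-rank approximation.
In \emph{ICML}, 2017.

\bibitem[CP15]{cp15}
M.~B. Cohen and R.~Peng.
$\ell_p$ row sampling by Lewis weights.
In \emph{STOC}, 2015.

\bibitem[DWZ$^+$19]{dwzzr19}
C.~Dan, H.~Wang, H.~Zhang, Y.~Zhou, and P.~Ravikumar.
Optimal analysis of subset-selection based $\ell_p$ low-rank approximation.
In \emph{NeurIPS}, 2019.

\bibitem[For02]{f02}
J.~Forster.
A linear lower bound on the unbounded error probabilistic communication complexity.
\emph{Journal of Computer and System Sciences}, 65(4), 2002.

\bibitem[GV18]{gv18}
N.~Gillis and S.~A. Vavasis.
On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation.
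\emph{Mathematics of Operations Research}, 43(4), 2018.

\bibitem[IP01]{ip01}
R.~Impagliazzo and R.~Paturi.
On the complexity of $k$-SAT.
\emph{Journal of Computer and System Sciences}, 62(2), 2001.

\bibitem[Kho06]{k06}
S.~Khot.
Ruling out PTAS for graph min-bisection, dense $k$-subgraph, and bipartite clique.
\emph{SIAM Journal on Computing}, 36(4), 2006.

\bibitem[Lok01]{l01}
S.~V. Lokam.
Spectral methods for matrix rigidity with applications to size-depth trade-offs and communication complexity.
\emph{Journal of Computer and System Sciences}, 63(3), 2001.

\bibitem[MW21]{mw21}
A.~V. Mahankali and D.~P. Woodruff.
Optimal $\ell_1$ column subset selection and a fast PTAS for low rank approximation.
In \emph{SODA}, 2021.

\bibitem[SWZ17]{swz17}
Z.~Song, D.~P. Woodruff, and P.~Zhong.
Low rank approximation with entrywise $\ell_1$-norm error.
In \emph{STOC}, 2017. arXiv:1611.00898.

\bibitem[Tal95]{t95}
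M.~Talagrand.
Concentration of measure and isoperimetric inequalities in product spaces.
\emph{Publications Math\'ematiques de l'IH\'ES}, 81, 1995.

\bibitem[TV10]{tv10}
T.~Tao and V.~Vu.
Random matrices: universality of ESDs and the circular law (with an appendix by M.~Krishnapur).
\emph{Annals of Probability}, 38(5), 2010.

\bibitem[Val77]{v77}
L.~G. Valiant.
Graph-theoretic arguments in low-level complexity.
In \emph{MFCS}, 1977.

\bibitem[Ver18]{v18}
R.~Vershynin.
\emph{High-Dimensional Probability}.
Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
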